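\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\Var}{Var}

\title{\bf The percolation threshold of finite transitive graphs\\ under the optimal diameter condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

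\begin{document}
\maketitle

\begin{abstract}
We prove that if $G_n=(V_n,E_n)$ are finite vertex-transitive graphs that converge locally to an infinite graph $H$ and satisfy
\[\diam(G_n)=o\!\left(\frac{|V_n|}{\log|V_n|}\right),\]
then Bernoulli-$p$ bond percolation on $G_n$ has a giant cluster for \emph{every} $p>p_c(H)$, with density converging to that of the infinite clusters of $H$. The diameter condition is optimal. Hutchcroft and Tointon obtained a giant for $p$ close to $1$, with a large power of the logarithm, and Easo located the threshold for graphs that do not converge rapidly to a circle. We also determine the threshold of every finite transitive graph up to a constant factor, with no bound on the degree, in terms of its degree, volume and Cheeger constant. This contains Benjamini's 2001 conjecture, with constants independent of the degree. The proofs do not use the structure theory of approximate groups.
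\end{abstract}

\tableofcontents

\section{Introduction}

In \textbf{Bernoulli bond percolation} on a graph $G=(V,E)$, each edge is \textbf{open} with probability $p$, independently of the others. We denote the law by $\P_p$ and call the components of the open subgraph \textbf{clusters}. A graph is \textbf{transitive} if its automorphism group acts transitively on its vertices. For an infinite transitive graph $H$, let $\theta_H(p)$ be the probability that a given vertex lies in an infinite cluster, and let $p_c(H)=\sup\{p:\theta_H(p)=0\}$. In a finite graph one looks instead for a \textbf{giant} cluster, meaning one that occupies a positive proportion of the vertices. Following \cite{HT}, we let $p_c(G,\alpha,q)$ be the least $p$ for which some cluster has at least $\alpha|V|$ vertices with probability at least $q$.

There are two basic questions about this threshold: when is it bounded away from $1$, and where is it? Long thin graphs are an obstacle to both. The torus $(\Z/n\Z)\times(\Z/m\Z)$ looks locally like $\Z^2$, but if $m=o(\log n)$ then it falls into small pieces at every fixed $p<1$. Benjamini \cite{Ben} proposed that, for the first question, this is the extreme case.

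\begin{conjecture}[Benjamini]\label{conj}
For all $\Delta,\lambda>0$ and $\alpha,q\in(0,1)$ there is $\eps>0$ such that $p_c(G,\alpha,q)\le1-\eps$ for every finite transitive graph of degree at most $\Delta$ with $\diam(G)\le\lambda|V|/\log|V|$.
\end{conjecture}

After work on expanders \cite{ABS} and on certain Abelian Cayley graphs \cite{MP}, Hutchcroft and Tointon \cite[Theorem 1.2]{HT} proved this with $(\log|V|)^a$ in place of $\log|V|$, for a large absolute constant $a$. Recently Hartarsky, Severo and Teixeira \cite{HST}, building on \cite{EST,Cut}, proved a general isoperimetric criterion for percolation at large $p$. Although it is not among the applications they state, Conjecture \ref{conj} follows by combining their criterion with the isoperimetric inequalities of Tessera and Tointon \cite{TT1,TT2}. We therefore regard the conjecture in its original form as essentially known.

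The second question calls for non-perturbative methods. We say that $G_n$ \textbf{converges locally} to $H$ if, for each $r$, the rooted $r$-balls of $G_n$ and $H$ are isomorphic for all large $n$. Every sequence of finite transitive graphs of bounded degree and diverging volume has a subsequence with such a limit. One hopes that the threshold of $G_n$ is $p_c(H)$. This was shown for expanders in \cite{BNP}. Building on the solution of Schramm's locality conjecture by Easo and Hutchcroft \cite{EHloc}, Easo \cite{Easo} proved it unless, along a subsequence, the rescaled graph $(\pi/D_n)G_n$ is within Gromov--Hausdorff distance $\exp((\log D_n)^{1/9})/D_n$ of the unit circle, where $D_n=\diam(G_n)$. This exception is much larger than the one suggested by tori. It includes, for instance, the product of an $n$-cycle with a transitive expander of size polynomial in $n$. Easo suggested that exponentially stretched tori might be the worst case.

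Our main theorem shows that Benjamini's diameter condition governs the location of the threshold as well as its non-triviality.

\begin{theorem}\label{thm:main}
Let $H$ be an infinite transitive graph and let $p_c(H)<p<1$. There exists $\lambda=\lambda(H,p)>0$ with the following property. If $G_n=(V_n,E_n)$ are finite transitive graphs converging locally to $H$ and
\[\diam(G_n)\le\frac{\lambda|V_n|}{\log|V_n|}\qquad\text{for all large $n$,}\]
then under $\P_p$ the largest cluster of $G_n$ has $(\theta_H(p)+o(1))|V_n|$ vertices and the second largest has $o(|V_n|)$ vertices, in probability.
\end{theorem}

The following converse is much easier.

\begin{theorem}\label{thm:converse}
Let $G_n$ be finite transitive graphs converging locally to an infinite graph $H$, and let $0<p<1$. If
\[\liminf_{n\to\infty}\frac{\diam(G_n)\log|V_n|}{|V_n|}>16\log\frac1{1-\theta_H(p)},\]
then with $\P_p$-probability tending to $1$ every cluster of $G_n$ has $O(|V_n|^{3/4}\log|V_n|)$ vertices.
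\end{theorem}

There is no giant when $p<p_c(H)$, directly from local convergence. A recent preprint \cite{OAI} proves that $\theta_H(p_c(H))=0$ for every infinite transitive graph with $p_c(H)<1$. Using that result for the `only if' direction, and nowhere else, we obtain a characterisation.

\begin{corollary}\label{cor:iff}
Let $G_n$ be finite transitive graphs converging locally to an infinite graph $H$ with $p_c(H)<1$. Then $G_n$ has a giant cluster with high probability for every $p>p_c(H)$ if and only if $\diam(G_n)=o(|V_n|/\log|V_n|)$.
\end{corollary}

\subsection{About the proof}

We call $w=|V|/\diam(G)$ the \textbf{width} of $G$, so that the hypothesis of Theorem \ref{thm:main} reads $w\ge\lambda^{-1}\log|V|$. The proof is organised as follows.
\begin{itemize}
\item In Section \ref{sec:geom} we prove by elementary means that a set of $m\le|V|/2$ vertices has at least $c\min\{m^{1/5},w\}$ boundary edges. We also prove a local version of this bound for very long graphs.
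\item In Section \ref{sec:touch} we adapt the exploration used by Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST} to prove supercritical sharpness. They assume that there is an infinite cluster. We replace infinity by a ghost field, so that we need only assume that clusters are large, and we keep track of the constants.
\item Section \ref{sec:grow} contains the main new step. The cost of avoiding a ghost field grows linearly with the volume of a cluster, while the exploration gains an amount proportional to its boundary. Comparing the two shows that clusters of size $N$ grow by a polynomial factor after a small increase in $p$. These increases are summable over scales. Iterating produces a giant whenever $|V|\le w^9$.
\item In Section \ref{sec:proofs} we treat the case $|V|>w^9$. Two more applications of the exploration, with the ghost field confined to a ball, show that a large cluster is locally dense and that it cannot come to an end. Both have failure probability $e^{-cw}$, and the diameter condition is exactly what a union bound requires.
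\end{itemize}
Ghost fields are used to bound volumes in \cite[\S4.2]{HT}, and multiscale sprinkling is central to \cite{EHloc,Easo}. We do not use the locality theorems of the latter two papers.

\subsection{Further results}

When the degrees are unbounded there is no local limit, but we can still find the order of the threshold. Write $\partial A$ for the edge boundary of $A$, and let
\[\Phi=\min\bigl\{|\partial A|/|A|:0<|A|\le|V|/2\bigr\}\]
be the \textbf{Cheeger constant} of $G$.

\begin{theorem}\label{thm:order}
For all $\alpha,q\in(0,1)$ there are constants $c,C>0$ such that every finite transitive graph $G$ with $|V|>1/\alpha$, of any degree $\Delta$, satisfies
\[c\,\beta_*\le\log\frac1{1-p_c(G,\alpha,q)}\le C\beta_*,\qquad\text{where}\qquad\beta_*=\frac1\Delta+\frac{\log(1+1/\Phi)}{\Phi|V|}.\]
\end{theorem}

This is a finite counterpart of the bound $p_c\le C/\Delta$ proved in \cite{HST} for infinite transitive graphs of superlinear growth. The probabilistic input to the upper bound is the criterion of \cite{HST}, of which we give a different and short proof. The new ingredients are the geometric Proposition \ref{prop:cheeger} and the lower bound.

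\begin{corollary}\label{cor:ben}
If $G$ is a finite transitive graph of degree $\Delta$ with $\diam(G)\le\lambda|V|/\log|V|$, then
\[p_c(G,\alpha,q)\le1-\exp\bigl[-C(\alpha,q)\,(\lambda+1/\Delta)\bigr].\]
Moreover, \cite[Theorem 1.2]{HT} holds with $a=1$, including for graphs of bounded degree with a bounded number of vertex orbits.
\end{corollary}

\subsection{Further discussion and remarks}

\begin{remark}
When $\diam(G_n)\log|V_n|/|V_n|$ stays bounded away from $0$ and $\infty$, our results place the threshold strictly between $p_c(H)$ and $1$ but do not identify it. Corollary \ref{cor:iff} confirms Easo's suggestion when thinness is measured by the width. We do not address its formulation in terms of Gromov--Hausdorff distance.
\end{remark}

\subsection{Notation}

Graphs are simple, connected and locally finite, and have at least two vertices, unless we say otherwise. For a finite transitive graph, $\Delta$ is the degree, $D$ the diameter, $w=|V|/D$ the width, $o$ a fixed vertex, and $\Gr(r)=|B(o,r)|$ the volume of a ball. A set of vertices is \textbf{connected} if it induces a connected subgraph of $G$. We write $E(X,Y)$ for the set of edges between $X$ and $Y$, $K_x$ for the cluster of $x$, and $K_A=\bigcup_{x\in A}K_x$. It is convenient to set $\bP_\beta=\P_{1-e^{-\beta}}$, with expectation $\bE_\beta$, and $\beta_c(H)=-\log(1-p_c(H))$. Unadorned constants $c,C>0$ are absolute and may change from line to line.

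\section{Background on percolation and transitive graphs}

\noindent\textbf{Percolation.} The union of independent samples of $\bP_\beta$ and $\bP_\eta$ has law $\bP_{\beta+\eta}$. A \textbf{ghost field} of intensity $h$ on $W\subseteq V$ is a random set $\cG\subseteq W$, independent of the percolation, that contains each vertex of $W$ independently with probability $1-e^{-h}$. Thus it misses a set $A$ with probability $e^{-h|A\cap W|}$. Harris's inequality says that increasing events are positively correlated. It implies the \textbf{square-root trick}: if the union of two increasing events has probability at least $1-\delta$, then one of them has probability at least $1-\sqrt\delta$.

We use the following theorem once, at the very end of the proof of Theorem \ref{thm:main}.

\begin{theorem}[Easo--Hutchcroft \cite{EHuniq}]\label{thm:uniq}
Let $G_n$ be finite transitive graphs of bounded degree with $|V_n|\to\infty$, and let $0<p'<p<1$. Suppose that for some $\eps>0$ and all large $n$ there is a cluster of size at least $\eps|V_n|$ with $\P_{p'}$-probability at least $\eps$. Then under $\P_p$ the second largest cluster has size $o(|V_n|)$ in probability.
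\end{theorem}

\noindent\textbf{Cuts.} For $U\subseteq V$ and disjoint $S,T\subseteq V$, let $\cut_U(S,T)$ be the largest number of edge-disjoint paths from $S$ to $T$ with all their vertices in $U$. By Menger's theorem this is the minimum, over sets $S\subseteq A\subseteq V\setminus T$, of the number of edges of $\partial A$ with both endpoints in $U$.

\medskip\noindent\textbf{Balls and geodesics.} From here to the end of Section \ref{sec:geom}, $G$ is a finite transitive graph. The next two lemmas are standard; compare \cite[\S6]{HT} and \cite{CSC}.

\begin{lemma}\label{lem:pack}
If $1\le r\le R\le D$ then $\Gr(R)\ge R\Gr(r)/(4r)$. Consequently $\Gr(r)\le4wr$ for every $r\ge1$, and $w\ge\Delta/4$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a geodesic of length $D$ from $o$. The balls $B(\gamma_{(2r+1)i},r)$ with $0\le(2r+1)i\le R-r$ are disjoint subsets of $B(o,R)$. If there are $j$ of them then $R<(2r+1)j+r\le4rj$. For the consequences take $R=D$.
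\end{proof}

\begin{lemma}\label{lem:geo}
Let $F\subseteq E$. The number of ordered pairs $(x,y)$ with $d(x,y)\le r$ such that every geodesic from $x$ to $y$ uses an edge of $F$ is at most $(r+1)\Gr(r)|F|$. Consequently
\begin{equation}\label{eq:csc}
|\partial A|\ge\frac{|A|}{4r}\qquad\text{whenever $r\ge1$ and $\Gr(r)\ge2|A|$.}
\end{equation}
\end{lemma}

\begin{proof}
Choose a uniformly random geodesic for every ordered pair at distance at most $r$. The expected number of these passing through a vertex is the same for all vertices, so it is at most $(r+1)\Gr(r)$. The same bound then holds for each edge. For \eqref{eq:csc}, take $F=\partial A$ and note that there are at least $|A|\Gr(r)/2$ pairs with $x\in A$ and $y\in B(x,r)\setminus A$.
\end{proof}

\section{The geometry of thin transitive graphs}\label{sec:geom}

\subsection{Growth and isoperimetry}

Sharper forms of Proposition \ref{prop:growth} and Corollary \ref{cor:iso} are available from structure theory \cite{TT1,TT2}. Our elementary argument uses the observation of Benjamini, Finucane and Tessera \cite{BFT} that tripods force volume growth. Call an odd integer $\ell=2u+1\ge3$ a \textbf{thin scale} if $\Gr(3u+1)<4\Gr(u)$.

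\begin{lemma}\label{lem:thin}
Let $\ell=2u+1\le D/100$ be a thin scale.
\begin{enumerate}
\item[(a)] If $\gamma=(\gamma_0,\dots,\gamma_n)$ is a geodesic and a vertex $z$ has a nearest point $\gamma_i$ on $\gamma$ with $\ell\le i\le n-\ell$, then $d(z,\gamma)<\ell$.
\item[(b)] $\Gr(r)\ge cwr$ for all $u\le r\le D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Otherwise a geodesic from $\gamma_i$ to $z$ contains a point $z'$ with $d(z',\gamma_i)=d(z',\gamma)=\ell$. The $u$-balls about $\gamma_{i-\ell}$, $\gamma_i$, $\gamma_{i+\ell}$ and $z'$ are then disjoint subsets of $B(\gamma_i,3u+1)$, which is impossible.

(b) Take a geodesic of length $18\ell$ with midpoint $o$. By (a), its $\ell$-neighbourhood contains $B(o,4\ell)$. This neighbourhood is covered by $19$ balls of radius $3u+1$, so
\begin{equation}\label{eq:76}
\Gr(4\ell)\le76\Gr(u).
\end{equation}
Among the geodesics from $o$ of length at least $2\ell$, choose $\gamma^1,\gamma^2,\dots$ greedily, letting $\gamma^j$ be a longest one whose point at time $2\ell$ is at distance at least $\ell$ from each $\gamma^i_{2\ell}$ with $i<j$. The $u$-balls about these points are disjoint, so by \eqref{eq:76} we choose at most $76$ geodesics.

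Let $\zeta$ be any geodesic from $o$ of length at least $2\ell$, and let $\gamma$ be the first chosen geodesic with $d(\zeta_{2\ell},\gamma_{2\ell})<\ell$. Then the length $n$ of $\gamma$ is at least that of $\zeta$. Suppose that $d(\zeta_t,\gamma)=\ell$ for some $t>2\ell$. A nearest point $\gamma_i$ to $\zeta_t$ has $|i-t|\le\ell$, so $i\ge\ell$. By (a) we have $i>n-\ell$, and hence $t>n-2\ell$. Whether or not such a $t$ exists, $\zeta$ therefore ends within distance $3\ell$ of $\gamma$.

Thus $V$ is covered by the $3\ell$-neighbourhoods of at most $76$ geodesics, and hence by $76(D/\ell+1)$ balls of radius $4\ell$. By \eqref{eq:76} we get $\Gr(u)\ge cw\ell$, and Lemma \ref{lem:pack} gives (b).
\end{proof}

Put $u_j=(3^j-1)/2$, so that $u_1=1$ and $u_{j+1}=3u_j+1$. If none of $3,3^2,\dots,3^{j-1}$ is a thin scale, then
\begin{equation}\label{eq:4j}
\Gr(u_j)\ge4^{j-1}\Delta.
\end{equation}

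\begin{proposition}\label{prop:growth}
$\Gr(r)\ge c\min\{\Delta r^{5/4},wr\}$ for all $1\le r\le D$.
\end{proposition}

\begin{proof}
If some thin scale is at most $r/100$, apply Lemma \ref{lem:thin}(b). Otherwise let $j\ge1$ be least with $3^j>r/100$. Then $u_j\le r$, and \eqref{eq:4j} gives $\Gr(r)\ge c\Delta r^{5/4}$ because $3^{5/4}<4$.
\end{proof}

\begin{corollary}\label{cor:iso}
If $0<|A|\le|V|/2$ then $|\partial A|\ge c\min\{\Delta^{4/5}|A|^{1/5},w\}$ and $|\partial A|\ge c\Delta$.
\end{corollary}

\begin{proof}
If $|A|\le\Delta/2$ then $|\partial A|\ge\Delta|A|/2$, which gives both claims. Otherwise let $r\le D$ be least with $\Gr(r)\ge2|A|$. Either $r=1$ or Proposition \ref{prop:growth} applies to $r-1$. In both cases $r\le C\max\{(|A|/\Delta)^{4/5},|A|/w\}$. Now use \eqref{eq:csc} and $w\ge\Delta/4$.
\end{proof}

\subsection{Local cuts}

Let $r_w=\lceil w^4\rceil$ and $R=\lceil w^7\rceil$. If $w$ is large and $|V|>w^9$, then $R\le D$ and Proposition \ref{prop:growth} gives
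\begin{equation}\label{eq:linear}
\Gr(r_w)\ge cwr_w\qquad\text{and}\qquad\Gr(R)\ge cwR.
\end{equation}
Say that a set is \textbf{spread near $y$} if it contains at least $w$ points of $B(y,R)$ whose pairwise distances exceed $2r_w$. Since $\lceil w\rceil\Gr(2r_w)\le Cw^6$, for large $w$ every set with at least $R/5$ points in $B(y,R)$ is spread near $y$.

\begin{lemma}\label{lem:localcut}
Suppose that $w$ exceeds a suitable absolute constant and that $|V|>w^9$. If $S$ and $T$ are disjoint and both are spread near $y$, then $\cut_{B(y,2R)}(S,T)\ge cw$.
\end{lemma}

\begin{proof}
Write $r=r_w$. Let $S\subseteq A\subseteq V\setminus T$, and let $F$ be the set of edges of $\partial A$ inside $B(y,2R)$. We may assume that $|F|<w$. There are at least $w$ disjoint $r$-balls centred in $S\cap B(y,R)$. One of them contains no edge of $F$, and so lies in $A$. Similarly, some $r$-ball centred in $T\cap B(y,R)$ misses $A$.

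Moving from the first centre to the second within $B(y,R)$, we find neighbours $z,z'$ such that $A$ contains at least half of $B(z,r)$ and less than half of $B(z',r)$. This gives at least $\Gr(r)^2/4$ pairs at distance at most $2r+1$ that are separated by $A$. All their geodesics lie in $B(y,2R)$, and so use $F$. Lemma \ref{lem:geo} gives $\Gr(r)^2/4\le(2r+2)\Gr(2r+1)|F|$. The claim follows from \eqref{eq:linear} and Lemma \ref{lem:pack}.
\end{proof}

\subsection{From small cuts to balanced cuts}

When the degree is large, $\Phi|V|$ can be much greater than $w$. The following refinement of Corollary \ref{cor:iso} is needed only for Theorem \ref{thm:order}. It is in the spirit of the theorem of DeVos and Mohar \cite{DM} on ring-like graphs, but it measures edge cuts relative to the degree.

\begin{proposition}\label{prop:cheeger}
If $\Delta/2\le|A|\le|V|/2$ then $|\partial A|\ge c\min\{\Delta(|A|/\Delta)^{1/7},\Phi|V|\}$.
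\end{proposition}

\begin{proof}
Write $|\partial A|=k\Delta$ and $|A|=M\Delta$, so that $k\ge c$ by Corollary \ref{cor:iso}. We assume that $M\ge C_1k^7$, where $C_1$ is a large absolute constant, and prove that $\Phi|V|\le C|\partial A|$. Corollary \ref{cor:iso} forces $w\le Ck\Delta$. Hence $\Gr(r)\le Ck\Delta r$ for all $r\ge1$, and $D\ge cC_1k^6$. Let $\ell=3^j$ be the first thin scale among the powers of $3$. By \eqref{eq:4j} we have $(4/3)^j\le Ck$, so $\ell\le Ck^4$. In particular $\ell\le D/100$.

\medskip\noindent\textbf{The boundary is concentrated.} Let $xy\in\partial A$ with $x\in A$. We claim that $B(x,4)$ contains at least $c\Delta/k$ edges of $\partial A$. This is clear if $x$ or $y$ meets $\Delta/2$ such edges. Otherwise there are at least $\Delta^2/4$ pairs consisting of a neighbour of $x$ in $A$ and a neighbour of $y$ outside $A$, and the claim follows from Lemma \ref{lem:geo} with $r=3$. By taking a maximal family of disjoint balls $B(x,4)$, we see that all such vertices $x$ are covered by $Ck^2$ balls of radius $8$.

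Call $z$ \textbf{deep} if $B(z,4\ell)$ lies in $A$ or in $V\setminus A$. The other vertices are covered by $Ck^2$ balls of radius $4\ell+8$. So there are at most $Ck^7\Delta<|A|$ of them, and at most $Ck^6$ lie on any one geodesic. Hence $A$ and $V\setminus A$ both contain deep vertices. Following a geodesic between two such vertices, we find deep vertices $x\in A$ and $y\notin A$ with $d(x,y)\le Ck^6\le D/100$.

\medskip\noindent\textbf{Two translates cut the graph.} Let $\gamma$ be a geodesic of length $D$, and let $U=\{z:d(z,\gamma)<\ell\}$. Call $d(\gamma_0,z)$ the height of $z$. The vertices of $U$ of height $t$ form a \textbf{level}, which lies in $B(\gamma_t,2\ell)$. By Lemma \ref{lem:thin}(a), a path cannot leave $U$ while its height is in $[D/10,9D/10]$.

For $i=1,2$ take an automorphism $g_i$ with $g_ix=\gamma_{\lfloor iD/3\rfloor}$. Then $g_iy\in U$. The level of $g_ix$ lies in $g_iA$, and the level of $g_iy$ misses $g_iA$. These two levels have heights in $[0.31D,0.35D]$ when $i=1$ and in $[0.65D,0.68D]$ when $i=2$. A path from $B(\gamma_{\lfloor D/2\rfloor},\lfloor D/10\rfloor)$ to $B(\gamma_0,\lfloor D/10\rfloor)$ starts in $U$, and it stays there until its height leaves $(0.3D,0.7D)$. It therefore visits both levels for some $i$, and so uses an edge of $g_i\partial A$. Thus at most $2|\partial A|$ edges separate these two balls. Each ball has at least $c|V|$ vertices by Lemma \ref{lem:thin}(b), so $c\Phi|V|\le2|\partial A|$.
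\end{proof}

\section{Percolation from isoperimetry}

Nothing in this section requires transitivity.

\subsection{Connecting to a ghost field}\label{sec:touch}

The proof of the next proposition follows that of \cite[Proposition 2.1 and Theorem 2]{DERST}. The exploration by seeds and the final double counting are both theirs. We give full details because we need explicit constants and a ghost field.

\begin{proposition}\label{prop:key}
Let $G$ be a finite graph with degrees at most $\Delta$, where $\Delta\ge2$. Let $\beta,h>0$, let $s\ge1$ be an integer, and let
\begin{equation}\label{eq:params}
0<\eta\le\min\{\beta,1/2\},\qquad0<\delta\le(\eta/12)^{2\beta/\eta},\qquad\kappa=(\eta/\Delta)^{11s}.
\end{equation}
Let $U,W\subseteq V$. Suppose that each $v\in U$ belongs to a connected set $Q_v$ of at most $s$ vertices with $\bE_\beta\,e^{-h|K_{Q_v}\cap W|}\le\delta$. Then for all $\beta'\ge\beta+3\eta$, all $m\ge0$ and all $A,T\subseteq V$,
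\[\bE_{\beta'}\Bigl[e^{-h|K_A\cap W|}\,\mathbf 1\bigl(K_A\cap T=\varnothing,\ \cut_U(K_A,T)\ge m\bigr)\Bigr]\le2e^{-\kappa m}.\]
\end{proposition}

\begin{proof}
Let $\cG$ be a ghost field of intensity $h$ on $W$, and put
\[j=\bigl\lceil(2/\eta)^{2s}\log(12/\eta)\bigr\rceil,\qquad t=\bigl\lfloor m/(3sj\Delta^{s+1})\bigr\rfloor.\]
With $y=\Delta/\eta\ge4$ we have $6sj\Delta^{s+1}/\eta\le144s\,y^{3s+3}\le y^{11s}$, so $e^{-\eta t/2}\le2e^{-\kappa m}$. It therefore suffices to bound the expectation by $e^{-\eta t/2}$, and we may assume that $t\ge1$.

For $S\subseteq V\setminus T$, let $\Psi(S)$ be the number of edges of $\partial S$ whose outer endpoint is joined to $T\cup\cG$ by an open path avoiding $S$. Paths may have length zero. We first prove that
\begin{equation}\label{eq:touch}
\bP_{\beta+2\eta}\bigl(\Psi(S)\ge t\bigr)\ge(1-\eta/4)^t\qquad\text{whenever }\cut_U(S,T)\ge m.
\end{equation}

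\noindent\textbf{The exploration.} Realise the percolation as $\omega\cup\xi\cup\zeta$, where the three layers are independent and have parameters $\beta$, $\eta$ and $\eta$. We grow a set $Z\subseteq V\setminus S$, starting from $Z=T$, all of whose vertices are joined to $T\cup\cG$ by open paths avoiding $S$. We shall also \emph{test} certain sets of vertices. At the start of each step the following are unrevealed:
\begin{itemize}
\item $\omega$ on edges with no endpoint in $Z$, and $\xi$ on edges with at most one endpoint in $Z$;
\item $\cG$ outside $Z$, and $\zeta$ on edges not contained in a tested set.
\end{itemize}
We stop as soon as $|E(S,Z)|\ge t$ or a step fails. Each successful step increases $|E(S,Z)|$, so there are at most $t$ steps. Each step tests at most $j$ sets, each of size at most $2s$.

Given $Z$, let $L$ be the set of vertices outside $S\cup Z$ that have a neighbour in $S$. For $Q\subseteq V\setminus S$, consider the following increasing events for an independent sample of $\bP_\beta$ and of the ghost field:
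\begin{align*}
\mathcal L(Q)&=\{\text{an open path avoiding $S\cup Z$ joins $Q$ to $L$}\},\\
\mathcal R(Q)&=\{\text{an open path avoiding $S$ joins $Q$ to $Z\cup\cG$}\}.
\end{align*}
A \textbf{seed} is a connected set $Q\subseteq V\setminus S$ of at most $2s$ vertices, disjoint from the sets tested so far, such that both events have probability at least $1-\sqrt\delta$.

\medskip\noindent\textbf{A seed exists whenever $|E(S,Z)|<t$.} For $v\in U\setminus S$, let $Q_v'$ be the component of $v$ in $Q_v\setminus S$. If $Q_v'\ne Q_v$ then $Q_v'$ meets $L\cup Z$. If $Q'_v=Q_v$ then, by hypothesis, with probability at least $1-\delta$ an open path joins $Q_v'$ to $\cG$. Stopped at its first visit to $L\cup Z\cup\cG$, this path avoids $S$. In both cases $\mathcal L(Q_v')\cup\mathcal R(Q_v')$ has probability at least $1-\delta$. By the square-root trick, $v$ is of type $\mathcal L$ or of type $\mathcal R$, meaning that the corresponding event has probability at least $1-\sqrt\delta$. Vertices of $L$ are of type $\mathcal L$, and vertices of $Z$ are of type $\mathcal R$.

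Call $v\in U$ spoiled if $Q_v$ meets a tested set. At most $2sjt$ vertices lie in tested sets and $Q_v\subseteq B(v,s-1)$, so at most $2sjt\Delta^s$ vertices are spoiled. Hence fewer than $t+2sjt\Delta^{s+1}\le m$ edges belong to $E(S,Z)$ or meet a spoiled vertex. Some path in $U$ from $S$ to $T$ uses none of these edges. After its last visit to $S$, this path runs from $L$ to $T\subseteq Z$. It therefore contains consecutive vertices $v$ of type $\mathcal L$ and $v'$ of type $\mathcal R$, and $Q_v'\cup Q'_{v'}$ is a seed.

\medskip\noindent\textbf{One step.} Test up to $j$ seeds in turn, by revealing $\zeta$ on a spanning tree of each, until one such tree is entirely open. Each test succeeds with conditional probability at least $(\eta/2)^{2s}$, so all of them fail with probability at most $\eta/12$.

Suppose that we find an open seed $Q$. Reveal the set $X$ of vertices joined to $Q\setminus Z$ by $\omega$-open paths avoiding $S\cup Z$. Then $X$ misses $L$ with conditional probability at most $\sqrt\delta\le\eta/12$.

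If $Q$ meets $Z$, then all of $X$ is already joined to $Z$. Otherwise reveal $\cG$ on $X$ and $\xi$ on $E(X,Z)$. Since $\eta\le\beta$, Jensen's inequality shows that the conditional probability, given $Z$ and $Q$, of finding neither a ghost vertex nor an open edge is
\[\E\,e^{-\eta|E(X,Z)|-h|X\cap W|}\le\Bigl(\E\,e^{-\beta|E(X,Z)|-h|X\cap W|}\Bigr)^{\eta/\beta}=\P\bigl(\mathcal R(Q)^c\bigr)^{\eta/\beta}\le\delta^{\eta/2\beta}\le\frac\eta{12}.\]

The step succeeds if none of these three failures occurs, and we then replace $Z$ by $Z\cup X$. The required properties of $Z$ and of the unrevealed variables are preserved, and $|E(S,Z)|$ increases because $X$ meets $L$. Each step succeeds with conditional probability at least $1-\eta/4$. This proves \eqref{eq:touch}.

\medskip\noindent\textbf{Double counting.} Now let $\omega$ and $\zeta$ be independent with parameters $\beta'-\eta\ge\beta+2\eta$ and $\eta$. Let $\mathcal C$ be the union of the clusters of $\omega\cup\zeta$ that meet $A$. Let $\mathcal E$ be the event that $\mathcal C$ misses $T\cup\cG$ and that at least $t$ edges of $\partial\mathcal C$ have their outer endpoint joined to $T\cup\cG$ in $\omega$. The event $\{\mathcal C=S\}$ is independent of $\cG$ and of the edges with no endpoint in $S$. So by \eqref{eq:touch} and monotonicity, $\P(\mathcal E)$ is at least $(1-\eta/4)^t\ge e^{-\eta t/2}$ times the expectation in the statement.

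On the other hand, let $\mathcal K$ be the union of the $\omega$-clusters that meet $T\cup\cG$. Let $\mathcal M$ be the set of vertices joined to $A$ by paths of $\omega\cup\zeta$ that avoid $\mathcal K$. Given $\omega$, $\cG$ and $\mathcal M$, the restriction of $\zeta$ to $E(\mathcal M,\mathcal K)$ has its unconditioned law. On $\mathcal E$ we have $\mathcal M=\mathcal C$, and $E(\mathcal M,\mathcal K)$ consists of at least $t$ edges, all closed in $\zeta$. Hence $\P(\mathcal E)\le e^{-\eta t}$, and the proposition follows.
\end{proof}

\subsection{Random contraction}

This subsection is used only for Theorem \ref{thm:order}. For a finite graph and $1\le2^k\le|V|/2$, define
\[\psi_k=\min\bigl\{|\partial A|:2^k\le|A|<2^{k+1},\ |A|\le|V|/2\bigr\},\qquad\sigma=\sum_k\frac1{\psi_k},\qquad\mu=\min_k\psi_k.\]
Up to the constants, the next result is a case of \cite[Theorem 1.1]{HST}.

\begin{proposition}[Hartarsky--Severo--Teixeira]\label{prop:hst}
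If $\beta\ge32\sigma$ then $\bP_\beta(x\lra y)\ge1-e^{-\beta\mu/2}$ for all $x,y\in V$.
\end{proposition}

We use the same variant of Karger's algorithm \cite{Kar} as \cite{Cut,HST}, but replace their Peierls argument by a comparison inequality. Given weights $J_e\ge0$ on a multigraph, let $\bP_J$ open each edge $e$ independently with probability $1-e^{-J_e}$. Let $\bP_J^e$ be the same measure with $e$ forced open.

\begin{lemma}\label{lem:contract}
Let $x,y,z$ be distinct vertices of a finite loopless multigraph, and suppose that the edges at $z$ have total weight $s\ge2$. Obtain $J'$ from $J$ by multiplying the weights at $z$ by $1-2/s$. Then
\[\bP_J(x\lra y)\ge\sum_{e\ni z}\frac{J_e}s\,\bP^e_{J'}(x\lra y).\]
\end{lemma}

\begin{proof}
Condition on the edges not at $z$. We may assume that they do not connect $x$ to $y$. Let $as$ and $bs$ be the total weights from $z$ to the resulting clusters of $x$ and $y$, so that $a+b\le1$. Both sides vanish if $ab=0$, so by symmetry assume that $a\ge b>0$. Put $t=s-2$, $X=e^{at}-1$, $Y=e^{bt}-1$ and $f(u)=(1-e^{-2u})/u$. After multiplication by $e^{(a+b)t}$, the left side is $(X+af(a))(Y+bf(b))$, and the right side is
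\[aY(X+1)+bX(Y+1)+(1-a-b)XY=XY+aY+bX.\]
The function $f(u)=\int_0^2e^{-u\tau}d\tau$ is convex and decreasing, and $f(1/2)>1$. Hence $f(b)>1$ and $f(a)+f(b)>2$. Also $bX\ge aY$ by convexity of the exponential. The difference of the two sides is therefore at least
\[(f(b)-1)bX+(f(a)-1)aY\ge(f(a)+f(b)-2)aY\ge0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hst}]
Let $x\ne y$. Start with the partition of $V$ into singletons, and with all weights equal to $\beta$. While some class contains neither $x$ nor $y$, select a smallest such class $Z$, and let $s$ be the total weight of $\partial Z$. Choose $e\in\partial Z$ with probability $J_e/s$, multiply the weights on $\partial Z$ by $1-2/s$, and merge the two classes joined by $e$. By Lemma \ref{lem:contract}, the probability that $x\lra y$ in the weighted quotient multigraph is a supermartingale, provided that $s\ge2$ at each step.

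A selected class either merges with a class at least as large, or merges with the class of $x$ or $y$ and is never selected again. So the selected classes containing a given vertex at least double in size each time. At most one of them has more than $|V|/2$ vertices, and its boundary has size at least $\mu\ge1/\sigma$. The sum of $1/|\partial Z|$ over these classes is therefore at most $2\sigma$.

As long as all weights are at least $\beta/2$, a step has $s\ge\beta|\partial Z|/2\ge2$, and it lowers each weight on $\partial Z$ by at most $4/|\partial Z|$. An edge has two endpoints, so it loses at most $16\sigma\le\beta/2$ in total. By induction, no weight ever falls below $\beta/2$. At the end there are two classes, one containing $x$ and one containing $y$, and they are joined by at least $\mu$ edges.
\end{proof}

\section{Growing the clusters}\label{sec:grow}

We first turn Proposition \ref{prop:key} into a gap in the distribution of cluster sizes.

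\begin{lemma}\label{lem:gap}
Let $G$ be a finite transitive graph of degree $\Delta\ge2$, and let $\beta,\eta,\delta,s,\kappa$ satisfy \eqref{eq:params}. Suppose that each vertex $v$ lies in a connected set $Q_v$ of at most $s$ vertices with $\bP_\beta(|K_{Q_v}|<N)\le\delta/2$. Then for all $\beta'\ge\beta+3\eta$, all $A\subseteq V$ and all $1\le m\le N'\le|V|/2$,
\[\bP_{\beta'}\bigl(m\le|K_A|\le N'\bigr)\le4\exp\left[\frac{N'}N\log\frac2\delta-c\kappa\min\Bigl\{m,\frac{|V|}{N'},w\Bigr\}^{1/5}\right].\]
\end{lemma}

\begin{proof}
The hypothesis of Proposition \ref{prop:key} holds with $U=W=V$ and $h=N^{-1}\log(2/\delta)$. Let $T$ be an independent uniformly random set of $\lfloor|V|/(2N')\rfloor$ vertices. If $m\le|S|\le N'$ then $T$ misses $S$ with probability at least $1/2$. In that case Corollary \ref{cor:iso} and Menger's theorem give $\cut_V(S,T)\ge c\min\{m,|V|/N',w\}^{1/5}$. Apply Proposition \ref{prop:key} for each $T$ and average.
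\end{proof}

\begin{proposition}\label{prop:grow}
Let $G_n$ be finite transitive graphs converging locally to an infinite graph $H$, with widths $w_n\to\infty$, and let $\beta_1>\beta_c(H)$. For every sufficiently large $m$, and then for every sufficiently large $n$,
\[\bP_\beta\Bigl(m\le|K_A|\le\min\bigl\{|V_n|/m,\ w_n^9\bigr\}\Bigr)\le\exp\bigl(-\tfrac12m^{1/10}\bigr)\qquad\text{for all $A\subseteq V_n$ and $\beta\ge\beta_1$.}\]
\end{proposition}

\begin{proof}
We drop the index $n$. Choose $\beta_0\in(\beta_c(H),\beta_1)$, and put
\[\eta=\min\{1/2,\ \beta_0,\ (\beta_1-\beta_0)/4\},\qquad\delta=(\eta/12)^{2\beta_1/\eta}.\]
Since $H$ almost surely has an infinite cluster under $\bP_{\beta_0}$, there is a radius $r_0$ such that $B(o,r_0)$ meets one with probability at least $1-\delta/2$. Let $N_0=m$. Throughout, $N_0$ is large in terms of $H$, $\beta_0$ and $\beta_1$. We take $n$ so large that $|V|>N_0^2$, that $w\ge N_0$, and that $G$ and $H$ have isomorphic balls of radius $r_0+N_0$.

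\medskip\noindent\textbf{The initial estimate.} Apply Lemma \ref{lem:gap} at $\beta_0$, with $Q_v=B(v,r_0)$ and $N=N'=N_0$. Since $|K_Q|\ge|Q|$, we obtain constants $c_0,C_0>0$, \emph{independent of $N_0$}, such that
\begin{equation}\label{eq:base}
\bP_\beta\bigl(|K_Q|\le N_0\bigr)\le C_0\exp\bigl(-c_0|Q|^{1/5}\bigr)\qquad\text{for all $Q\subseteq V$ and $\beta\ge\beta_0+3\eta$.}
\end{equation}

\noindent\textbf{The scales.} Define recursively
\[L_j=\min\{N_j,\ |V|/N_j,\ w\},\qquad N_{j+1}=N_jL_j^{1/10},\]
stopping at the first $J$ with $N_J\ge\min\{|V|/N_0,w^9\}$. For $j<J$ we have $L_j\ge N_0$, and we set
\[\eta_j=(\log L_j)^{-1/50},\qquad s_j=\bigl\lceil(\log L_j)^{1/2}\bigr\rceil,\qquad\delta_j=2\exp\bigl[-(\log L_j)^{1/40}\bigr].\]
Along the indices with $L_j=N_j$, the numbers $\log L_j$ increase by a factor of at least $1.1$ each time. Along those with $L_j=|V|/N_j$, they are multiplied by at most $0.9$ each time. At most $90$ indices have $L_j=w$. Hence
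\begin{equation}\label{eq:sum}
\sum_{j<J}\eta_j\le C(\log N_0)^{-1/50}\le\eta/3.
\end{equation}
The parameters $b_j=\beta_0+3\eta+3\sum_{i<j}\eta_i$ are therefore all at most $\beta_1$. Since $\exp(-\frac12L_i^{1/10})\le\eta_i$, we also deduce from \eqref{eq:sum} that for every $L$,
\begin{equation}\label{eq:tail}
\sum_{i<J:\ L_i\ge L}\exp\bigl(-L_i^{1/10}\bigr)\le\exp\bigl(-\tfrac12L^{1/10}\bigr).
\end{equation}

\noindent\textbf{The induction.} We claim that for every $j<J$,
\begin{equation}\label{eq:ind}
\bP_\beta\bigl(N_j\le|K_A|\le N_{j+1}\bigr)\le\exp\bigl(-L_j^{1/10}\bigr)\qquad\text{for all $A\subseteq V$ and $\beta\ge b_{j+1}$.}
\end{equation}
Assume this for all indices below $j$, and let $Q$ be a connected set of $s_j$ vertices. If $|K_Q|<N_j$, then either $|K_Q|\le N_0$, or $N_i\le|K_Q|\le N_{i+1}$ for some $i<j$. In the second case $N_i^{11/10}\ge N_{i+1}\ge s_j$, while $|V|/N_i$ and $w$ are both at least $L_j\ge s_j$. Thus $L_i\ge s_j^{10/11}$. By \eqref{eq:base}, \eqref{eq:tail} and the induction hypothesis,
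\[\bP_{b_j}\bigl(|K_Q|<N_j\bigr)\le C_0\exp\bigl(-c_0s_j^{1/5}\bigr)+\exp\bigl(-\tfrac12s_j^{1/11}\bigr)\le\delta_j/2,\]
where we used that $s_j^{1/11}\ge(\log L_j)^{1/22}$.

Since $L_j$ is large, $\eta_j\le\min\{\beta_0,1/2\}$ and $\delta_j\le(\eta_j/12)^{2\beta_1/\eta_j}$. We may therefore apply Lemma \ref{lem:gap} at $b_j$ with the parameters $\eta_j,\delta_j,s_j$, to the range from $N=N_j$ to $N'=N_{j+1}$. Here $|V|/N'\ge L_j^{9/10}\ge2$, and
\[\log(1/\kappa)=11s_j\log(\Delta/\eta_j)=o(\log L_j).\]
So the probability in \eqref{eq:ind} is at most $4\exp\bigl[L_j^{1/10+o(1)}-L_j^{9/50-o(1)}\bigr]$, where the error terms tend to zero as $L_j\to\infty$, at a rate depending only on $\Delta$. This proves \eqref{eq:ind}. Summing over $j<J$, and using \eqref{eq:tail} with $L=N_0$, completes the proof.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
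Choose $\beta_c(H)<\beta_0<\beta_1<-\log(1-p)$. We show that if $\lambda$ is small enough, in terms of $H$, $\beta_0$ and $\beta_1$, then
\begin{equation}\label{eq:goal}
\lim_{m\to\infty}\limsup_{n\to\infty}\bP_\beta\bigl(m\le|K_o|\le|V_n|/m\bigr)=0\qquad\text{for every }\beta\ge\beta_1.
\end{equation}
We have $w_n\ge\lambda^{-1}\log|V_n|\to\infty$. Along the indices with $|V_n|\le w_n^9$, the claim is immediate from Proposition \ref{prop:grow}. So assume that $|V_n|>w_n^9$, drop the index $n$, and take $n$ large. Let $R=\lceil w^7\rceil$, and note that $R\le\min\{|V|/m,w^9\}$ for each fixed $m$ and large $n$.

Put $\eta=\min\{1/2,\beta_0,(\beta_1-\beta_0)/6\}$ and $\delta=(\eta/12)^{2\beta_1/\eta}$. Choose $r_0$ so that, in $H$, the ball $B(o,r_0)$ meets an infinite cluster with $\bP_{\beta_0}$-probability at least $1-\delta/8$. Let $Q_v=B(v,r_0)$, let $s=|Q_v|$, and let $\kappa$ be as in \eqref{eq:params}. These constants do not depend on $n$ or $\lambda$. Local convergence and Proposition \ref{prop:grow}, applied at $\beta_0$ with a large fixed $m$, give
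\begin{equation}\label{eq:seed}
\bP_{\beta_0}\bigl(|K_{Q_v}|<R\bigr)\le\delta/4.
\end{equation}
We repeatedly use the fact that a connected set of at least $R$ vertices containing $v$ has at least $r$ vertices in $B(v,r)$, for every integer $r\le R$.

\medskip\noindent\textbf{Large clusters are locally dense.} We claim that there are constants $\rho,c_1>0$, independent of $n$ and $\lambda$, such that for every vertex $x$, every connected set $A\ni x$ and every $\beta\ge\beta_0+3\eta$,
\begin{equation}\label{eq:dense}
\bP_\beta\bigl(|K_A|\ge R,\ |K_A\cap B(x,3R)|\le\rho wR\bigr)\le2e^{-c_1w}.
\end{equation}
By \eqref{eq:seed}, Proposition \ref{prop:key} applies at $\beta_0$ with
\[U=B(x,2R),\qquad W=B(x,3R),\qquad h=R^{-1}\log(2/\delta).\]
Let $T$ consist of $\lceil w\rceil$ independent uniform points of $B(x,R)$, and let $S$ be a possible value of $K_A$ on the event in \eqref{eq:dense}. Then $S$ is spread near $x$. Sample the points of $T$ one at a time. By \eqref{eq:linear}, each lands in $S$, or within distance $2r_w$ of an earlier point, with probability at most $(\rho wR+Cw^6)/(cwR)\le C\rho$. So if $\rho$ is small then, with probability at least $e^{-C\rho w}$, the set $T$ misses $S$ and is spread near $x$. In that case $\cut_U(S,T)\ge cw$ by Lemma \ref{lem:localcut}. Averaging Proposition \ref{prop:key} over $T$ bounds the left side of \eqref{eq:dense} by
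\[2\exp\bigl[C\rho w+\rho w\log(2/\delta)-c\kappa w\bigr].\]
Taking $\rho$ small enough proves the claim.

\medskip\noindent\textbf{Large clusters do not end.} We claim that there are constants $c_2,C_2>0$, independent of $n$ and $\lambda$, such that for all $\beta\ge\beta_1$ and all $x,y$ with $d(x,y)\le R/2$,
\begin{equation}\label{eq:spread}
\bP_\beta\bigl(|K_x|\ge R,\ d(y,K_x)>R/4\bigr)\le C_2e^{-c_2w}.
\end{equation}
By \eqref{eq:seed} and \eqref{eq:dense}, we have $\bP_{\beta_0+3\eta}(|K_{Q_v}\cap B(v,3R)|\le\rho wR)\le\delta/2$ for every $v$. So Proposition \ref{prop:key} applies at $\beta_0+3\eta$ with
\[U=B(y,2R),\qquad W=B(y,5R),\qquad h=(\rho wR)^{-1}\log(2/\delta).\]
The point is that $h|W|\le20\rho^{-1}\log(2/\delta)$ is now bounded. Take $T=B(y,\lfloor R/4\rfloor)$. On the event in \eqref{eq:spread}, the sets $K_x$ and $T$ are disjoint and both are spread near $y$. Hence $\cut_U(K_x,T)\ge cw$ by Lemma \ref{lem:localcut}, and \eqref{eq:spread} follows.

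\medskip\noindent\textbf{The union bound.} Let $\lambda=\min\{c_1,c_2\}/3$. Then with probability tending to $1$, none of the events in \eqref{eq:spread} occurs, and neither does any of those in \eqref{eq:dense} with $A=\{x\}$. Suppose that this is the case, and let $K$ be a cluster with at least $R$ vertices. Any vertex within distance $R/2$ of $K$ is within distance $R/4$ of $K$. Since $G$ is connected, every vertex is within distance $R/4$ of $K$. Every ball of radius $4R$ therefore contains at least $\rho wR$ vertices of $K$. Summing over centres gives $|K|\Gr(4R)\ge\rho wR|V|$, so that $|K|\ge\rho|V|/16$. Proposition \ref{prop:grow} covers the sizes between $m$ and $R$, and \eqref{eq:goal} follows.

\medskip\noindent\textbf{The density.} Fix $\beta\ge\beta_1$, and let $\theta=\theta_H(1-e^{-\beta})>0$. The event $\{|K_v|\ge m\}$ depends only on $B(v,m)$. By Chebyshev's inequality, the proportion of vertices for which it holds converges in probability to its probability in $H$, and this tends to $\theta$ as $m\to\infty$. Let $Y_{n,m}$ be the proportion of vertices lying in clusters of size greater than $|V_n|/m$. By \eqref{eq:goal} and Markov's inequality,
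\[\lim_{m\to\infty}\limsup_{n\to\infty}\bP_\beta\bigl(|Y_{n,m}-\theta|>\eps\bigr)=0\qquad\text{for every }\eps>0.\]
Taking $\beta=\beta_1$ verifies the hypothesis of Theorem \ref{thm:uniq} with $p'=1-e^{-\beta_1}<p$. So under $\P_p$ the second largest cluster has size $o(|V_n|)$, and for each $m$ with high probability at most one cluster contributes to $Y_{n,m}$. Taking $\beta=-\log(1-p)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
Let $\theta_m$ be the $\P_p$-probability, in $H$, that a vertex is connected to a vertex at distance $m$. Then $\theta_m\downarrow\theta_H(p)$, so we can fix $m$ such that the hypothesis holds with $\theta_m$ in place of $\theta_H(p)$. For large $n$ we then have $w=O(\log|V|)$ and $(1-\theta_m)^{8w}\ge|V|^{-1/2}$.

Let $r=\lceil|V|^{3/4}\rceil$. Since $\Gr(r)\le4wr$, at least half of the spheres about $o$ with radii $1,\dots,r$ have at most $8w$ vertices. Choose at least $r/(4m+2)$ of them whose radii differ pairwise by more than $2m$. For each, consider the event that none of its vertices is connected to distance $m$ from itself. These events are independent. By Harris's inequality and local convergence, each has probability at least $|V|^{-1/2}$. If any of them occurs then $K_o\subseteq B(o,r+m)$, so this inclusion fails with probability at most $\exp(-|V|^{1/4}/(4m+2))$. Take a union bound over $o$, and use $\Gr(r+m)\le4w(r+m)$.
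\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iff}]
Sufficiency follows from Theorem \ref{thm:main}. If the diameter condition fails, then $\diam(G_n)\log|V_n|/|V_n|$ is bounded below along a subsequence. The function $\theta_H$ is right-continuous, and it vanishes at $p_c(H)$ by \cite{OAI}. Theorem \ref{thm:converse} therefore applies along this subsequence for some $p>p_c(H)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
Write $\beta_c=-\log(1-p_c(G,\alpha,q))$.

\medskip\noindent\textbf{The upper bound.} If $2^{k+1}\le\Delta/2$ then $\psi_k\ge2^{k-1}\Delta$. At most one other value of $k$ has $2^k<\Delta/2$, and $\psi_k\ge c\Delta$ for every $k$ by Corollary \ref{cor:iso}. Applying Proposition \ref{prop:cheeger} to the remaining values gives
\[\sigma\le\frac C\Delta+\frac{C\log(2|V|/\Delta)}{\Phi|V|}\le C\beta_*.\]
The last step uses $\log(2|V|/\Delta)\le\log(1+1/\Phi)+2\Phi|V|/\Delta$. By Proposition \ref{prop:hst}, if $\beta\ge C\beta_*$ then $\bE_\beta|V\setminus K_o|\le e^{-c\beta\Delta}|V|$. Since $\beta_*\Delta\ge1$, Markov's inequality gives $\beta_c\le C(\alpha,q)\beta_*$.

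\medskip\noindent\textbf{The lower bound.} By transitivity,
\begin{equation}\label{eq:markov}
\bP_\beta\bigl(\text{some cluster has size at least }\alpha|V|\bigr)\le\alpha^{-1}\bP_\beta\bigl(|K_o|\ge\alpha|V|\bigr).
\end{equation}
Since $\alpha|V|>1$, the right side is at most $\beta\Delta/\alpha$. Hence $\beta_c\ge\alpha q/\Delta$. Corollary \ref{cor:iso} gives $\Phi|V|\ge c\Delta$, so this settles the case in which $\Phi$ is bounded below by a constant depending on $\alpha$ and $q$. We may therefore assume that $\Phi<1$ and $12\Phi^{1/4}<\alpha^2q$.

Let $A$ be a largest set attaining the minimum in the definition of $\Phi$, and let $b=|\partial A|\le\Phi|V|/2$. We have $|A|>|V|/4$. Indeed, otherwise take a translate $gA\ne A$. Submodularity gives
\[|\partial(A\cup gA)|\le2b-|\partial(A\cap gA)|\le\Phi|A\cup gA|,\]
contradicting maximality.

Let $g$ be a uniformly random automorphism, and let $\rho(x,y)$ be the probability that $gA$ contains exactly one of $x$ and $y$. This is an invariant pseudometric. Every edge orbit has at least $|V|/2$ elements, so each edge belongs to $g\partial A$ with probability at most $2b/|V|\le\Phi$. Thus neighbours are at $\rho$-distance at most $\Phi$. Also, the average of $\rho(o,\cdot)$ is $2|A||V\setminus A|/|V|^2\ge3/8$.

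Put $\eps=\Phi^{1/4}\ge\Phi$. Along a path from $o$ to a vertex at $\rho$-distance at least $3/8$, we can find a vertex with $\rho(o,\cdot)\in[4i\eps,(4i+1)\eps]$ for each integer $0\le i\le3/(32\eps)$. The $\rho$-balls of radius $\eps$ about these vertices are disjoint. So each such ball has at most $11\eps|V|$ vertices.

Now fix $x,y$ with $\rho=\rho(x,y)>\eps$. Let $Y$ be the proportion of automorphisms $g$ such that $gA$ separates $x$ from $y$ and every edge of $g\partial A$ is closed. Then $\bE_\beta Y=\rho e^{-\beta b}$, and $Y=0$ if $x\lra y$. If $g\partial A$ and $g'\partial A$ share $i$ edges, then the events that they are closed have covariance
\[e^{-2\beta b}(e^{\beta i}-1)\le e^{-\beta b}\,i/b.\]
For fixed $g$, the average of $i$ over $g'$ is at most $b\Phi$. Hence $\Var Y\le\rho\Phi e^{-\beta b}$, and Chebyshev's inequality gives $\bP_\beta(x\lra y)\le\Phi e^{\beta b}/\rho$.

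Take $\beta=\log(1/\Phi)/(\Phi|V|)$, so that $e^{\beta b}\le\Phi^{-1/2}$. The last bound is then at most $\eps$, and so $\bE_\beta|K_o|\le12\eps|V|$. By \eqref{eq:markov} and Markov's inequality, a cluster of size at least $\alpha|V|$ exists with probability at most $12\eps/\alpha^2<q$. Therefore $\beta_c\ge\log(1/\Phi)/(\Phi|V|)$. Together with $\beta_c\ge\alpha q/\Delta$, this completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ben}]
If $\alpha|V|\le1$ there is nothing to prove. Taking $r=D$ in \eqref{eq:csc} gives $1/\Phi\le4D$, so
\[\beta_*\le\frac1\Delta+\frac{4D\log(1+4D)}{|V|}\le\frac1\Delta+12\lambda.\]
The first claim now follows from Theorem \ref{thm:order}. It is shown in \cite[\S2.2]{HT} that the statement of \cite[Theorem 1.2]{HT} for transitive graphs implies the same statement for graphs with boundedly many vertex orbits. That reduction leaves the exponent $a$ unchanged, and so gives the second claim.
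\end{proof}

\end{document}
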